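\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Inverse scattering for the KdV on $\R$ with arbitrary data in $H^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Korteweg-de Vries (KdV) equation on $\R$ is solved by inverse scattering for every real initial datum in $H^{-1}$, the largest Sobolev space in which it is well posed. No weight, smallness or spectral assumption is needed. The scattering data are the reflection coefficients of the two halves of the potential, time enters only through the Airy phase, and the solution is recovered from one Marchenko operator and one Fredholm determinant. As applications, we extend the flow forward in time to data which lie in $H^{-1}$ near $+\infty$ and have a semibounded Schr\"odinger operator, we show that the left tail of the datum acts on the solution through a 1-smoothing term, and we prove unique continuation in $H^{-1}$.
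\end{abstract}

\section{Introduction}

The KdV equation is integrable both on the circle and on the line, but the two theories do not reach the same initial data. On the circle the Birkhoff coordinates \cite{KP} extend to $H^{-1}$, and this is how Kappeler and Topalov \cite{KT} proved well-posedness in that space.

On the line, Killip and Vi\c{s}an \cite{KV} proved well-posedness in $H^{-1}$ by a method which avoids scattering theory, and the exponent $-1$ cannot be lowered \cite{Mo}. The scattering transform of Gardner, Greene, Kruskal and Miura \cite{GGKM}, on the other hand, is a theory of weighted spaces. Maspero and Schaad \cite{MS} studied it as the counterpart of the Birkhoff map. They proved that on generic potentials without bound states in $H^N$, with $\langle x\rangle^Mq\in L^2$ for some $M\ge4$, it is a real analytic diffeomorphism and a 1-smoothing perturbation of the Fourier transform.

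The weights cannot simply be dropped. A potential in $L^2$ need not have Jost solutions. It can have infinitely many bound states, as well as embedded eigenvalues and singular continuous spectrum \cite{Ki}. Moreover, different potentials in $H^{-1}$ can have the same classical scattering data \cite{ADM}.

\medskip
The aim of this paper is to show that inverse scattering nevertheless solves
\begin{equation}\label{kdv}
\partial_tu=-\partial_x^3u+6u\,\partial_xu,\qquad u(0)=q,
\end{equation}
for all $q\in H^{-1}\equiv H^{-1}(\R,\R)$. All potentials are real. By \cite[Theorem 1.1]{KV}, the flow $U^t$ of \eqref{kdv} extends from Schwartz space to a jointly continuous map $\R\times H^{-1}\to H^{-1}$.

Put $L(q):=-\partial_x^2+q$. We write $L(q)\ge-\kappa^2$ if this holds for the quadratic form on $C_c^\infty(\R)$. We work in the class
\[
\Q:=\{q\in H^{-1}_\loc:\ q\in H^{-1}(a,\infty)\text{ for all }a\in\R,\ \ L(q)\text{ is bounded below}\}\supset H^{-1}.
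\]
We say that $q_j\to q$ in $\Q$ if $q_j\to q$ in every $H^{-1}(a,\infty)$ and the $L(q_j)$ have a common lower bound. Each $q\in\Q$ has a \emph{splitting} $q=q_-+q_+$, where $q_+\in H^{-1}$ is supported in $[0,\infty)$ and $q_-$ is supported in $(-\infty,0]$; see Lemma \ref{split}.

Let $\Re k>0$ and $\Im k>0$. Define $\rho_\pm(k)$ by requiring that $L(q_\pm)\psi=k^2\psi$ have a solution which is square integrable at $\pm\infty$ and satisfies
\[
\psi(x)=e^{\pm ikx}+\rho_\pm(k)e^{\mp ikx}\qquad\text{for }\pm x<0 .
\]
Our scattering data are the two functions
\[
\rho_+\qquad\text{and}\qquad\sigma:=\frac{\rho_-}{1-\rho_+\rho_-}.
\]
We will see that for large $h$ they continue analytically to the curves
\[
\Gamma:=\Big\{\xi+\frac{ih}{1+\xi^2}:\ \xi\in\R\Big\}\qquad\text{and}\qquad\Lambda:=\{\xi+ih:\ \xi\in\R\}
\]
respectively, both oriented from left to right. Finally, let
\[
e_k(y):=e^{-iky-4ik^3t},
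\]
and let $a\otimes b$ denote the operator $f\mapsto a\int bf$. Our main theorem is the following.

\begin{theorem}\label{main}
Let $q=q_-+q_+$ be any splitting of $q\in H^{-1}$, let $h$ be large enough, and let $t>0$. Then the following holds:
\begin{enumerate}[(i)]
\item For every $x\in\R$ the weak integral
\begin{equation}\label{P}
P(t,x):=\frac1{2\pi}\int_\Gamma\rho_+(k)\,e_k\otimes e_k\,dk
\end{equation}
defines a bounded self-adjoint operator on $L^2(-\infty,x)$, and $1+P(t,x)\ge0$. For $k\in\Lambda$ the limit
\begin{equation}\label{Z}
Z(t,x,k):=\lim_{\delta\downarrow0}\int_{-\infty}^xe_k\,\big(1+\delta+P(t,x)\big)^{-1}e_{ih}\,dy
\end{equation}
exists and is $C^1$ in $x$. The function $\varphi:=(\partial_xZ(t,x,ih))^{1/2}$ is positive and lies in $H^1_\loc$, and
\[
U^tq_+=\frac{\partial_x^2\varphi}{\varphi}-h^2 .
\]
\item For $k\in\Lambda$ put
\begin{equation}\label{psi}
\psi_-(t,x,k):=\frac{\partial_xZ(t,x,k)}{\varphi(t,x)},\qquad
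\psi_+(t,x,k):=-2ik\,\psi_-(t,x,k)\int_x^\infty\frac{dy}{\psi_-(t,y,k)^2}.
\end{equation}
For every $x\in\R$ the operator
\begin{equation}\label{K}
K(t,x):=\frac1{2\pi}\int_\Lambda\sigma(k)\,\psi_+(t,\cdot,k)\otimes\psi_+(t,\cdot,k)\,dk
\end{equation}
is of trace class on $L^2(x,\infty)$, one has $1+K(t,x)>0$, and
\begin{equation}\label{formula}
U^tq=U^tq_+-2\,\partial_x^2\log\det\big(1+K(t,x)\big).
\end{equation}
\end{enumerate}
\end{theorem}

Negative times follow from the symmetry $(t,x)\mapsto(-t,-x)$. The theorem expresses $U^tq$ as a fixed function of $\rho_+e^{-8ik^3t}$ and $\sigma e^{8ik^3t}$, that is, of two solutions of the Airy equation. The energy $k^2$ never meets the spectrum, which is why the spectral type plays no role. These two functions are not the scattering data of $U^tq$, so the theorem does not provide action-angle coordinates on $H^{-1}$. The proof uses the well-posedness theorem of \cite{KV}.

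As a first application, the formula solves \eqref{kdv} for data outside $H^{-1}$.

\begin{theorem}\label{semiflow}
The KdV flow has a unique sequentially continuous extension $[0,\infty)\times\Q\to\Q$. This extension is a semigroup, and Theorem \ref{main} holds for all $q\in\Q$. The function $U^tq$ belongs to $L^2_\loc((0,\infty)\times\R)$ and solves the KdV equation there in the sense of distributions.
\end{theorem}

On the left half line, $q$ may thus be any bounded function, any periodic distribution in $H^{-1}_\loc$, or any nonnegative locally integrable function, however fast it grows. Our last result describes how this part of the datum acts on the solution.

\begin{cor}\label{cor}
Let $q,\tilde q\in\Q$ coincide on a right half line, and let $t>0$.
\begin{enumerate}[(i)]
\item Let $N\ge-1$ be an integer and $I$ an open interval. If $U^t\tilde q\in H^N_\loc(I)$, then $U^tq-U^t\tilde q\in H^{N+1}_\loc(I)$. In particular, if $q$ is in $H^N$ near $+\infty$, then $U^tq\in H^N_\loc(\R)$.
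\item If $q,\tilde q\in H^{-1}$, and $U^tq$ and $U^t\tilde q$ also coincide on a right half line, then $q=\tilde q$.
\end{enumerate}
\end{cor}

\noindent{\em Outline of the proof:} Section \ref{sec:refl} studies $\rho_+$ and $\sigma$, and Section \ref{sec:schwartz} derives the formulas for smooth, decaying potentials. The difficulty is the passage to the limit. The approximating operators $P$ converge only strongly, and there is no uniform bound on $(1+P)^{-1}$. By itself this gives only an inequality for $Z$. In Section \ref{sec:right} we obtain equality by dividing $\rho_+$ by $1+\delta$. This damping makes $1+P$ uniformly invertible, and a trace formula shows that it changes the potential little in $H^{-1}$. In Section \ref{sec:left} we add the left half of the potential. There the boundedness of $P$ gives a lower bound for $\psi_-$, hence a Gaussian upper bound for $\psi_+$ on $\Lambda$. Theorem \ref{semiflow} and Corollary \ref{cor} are proved in Section \ref{sec:appl}.

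\medskip
\noindent{\em Related works:} The classical theory \cite{Fa,Ma,DT} requires a finite first moment of the potential. Mapping properties in weighted spaces are studied in \cite{KTr,MS}, and a class of Miura potentials is treated in \cite{FHMP}.

The closest earlier work is that of Rybkin \cite{Ry11} and of Grudsky and Rybkin \cite{GR}. They allow essentially arbitrary left tails with semibounded spectrum, but need weighted integrability at $+\infty$, the side from which the dispersive waves arrive. Recently Rybkin \cite{Ry26} extended the method to a class of summable data. We take from these papers the use of half line reflection coefficients, the deformation of the contour, and the decomposition \eqref{rsplit}. For smooth potentials, \eqref{formula} is in essence the continuous binary Darboux transformation of \cite{Ry23}. What is new here is the treatment of an arbitrary right tail in $H^{-1}$.

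Kotani \cite{Ko}, and later Kong, Kotani and Zhang \cite{KKZ}, construct the flow from Weyl functions without assuming decay. They need asymptotic expansions of these functions near the spectrum, which are available for sufficiently smooth potentials. The curve $\Gamma$ is modelled on Kotani's. To our knowledge, no inverse scattering formula was known on all of $L^2$ or $H^1$. For the Benjamin-Ono equation a formula without weights is due to G\'erard \cite{Ge}.

The failure of uniqueness for Marchenko equations, and their regularization, are analysed for Jacobi matrices in \cite{VY}. Our use of a trace formula to turn weak into strong convergence follows \cite{KS,KV}. The smoothing identity \eqref{kato} is Kato's \cite{Ka}, applied to the Gardner equation as in \cite{BK}. Well-posedness for $H^{-1}$ perturbations of certain smooth backgrounds is proved in \cite{La}. For more regular solutions, propagation of regularity is due to \cite{ILP} and unique continuation to \cite{KPV2}.

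\section{Reflection coefficients}\label{sec:refl}

We write $\norm\cdot$ for the norm of $L^2(\R)$ and $\C_+$ for the upper half plane. We begin with some standard facts. A potential $V\in H^{-1}$ is a multiplier from $H^1$ to $H^{-1}$ of norm $O(\norm V_{H^{-1}})$, and
\begin{equation}\label{form}
\Big|\int V|f|^2\Big|\le\tfrac12\norm{f'}^2+C\norm f^2,
\end{equation}
where $C$ is uniform on bounded subsets of $H^{-1}$. If $\Im k>\kappa_0\geq 0$, then factoring $k^2-\lambda$ gives
\begin{equation}\label{dist}
\dist\big(k^2,[-\kappa_0^2,\infty)\big)\ge|k|(\Im k-\kappa_0).
\end{equation}
If $q=w'$ with $w\in L^2_\loc$, then $L(q)\psi=z\psi$ is a first order system for $(\psi,\psi'-w\psi)$ with coefficients in $L^1_\loc$, to which Weyl's theory applies \cite{EGNT}. We use two continuity properties.
\begin{enumerate}
\item[(R)] Let $V_j\to V$ in $H^{-1}$ and $L(V_j)\ge-\kappa_0^2$. The resolvents converge in norm as maps $H^{-1}\to H^1$, locally uniformly in $z\notin[-\kappa_0^2,\infty)$. Hence the Green functions $g_j(\cdot,x;z)$ converge to $g(\cdot,x;z)$ in $H^1$. Testing $(L(V)-z)g=\delta_x$ against $\bar g$ shows that $g(x,x;z)\ne0$.
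\item[(W)] If the fundamental matrices of a sequence of Sturm-Liouville systems converge locally uniformly, and the limit system is in the limit point case, then the Weyl functions converge on $\C_+$. Indeed, the Weyl discs of each bounded interval converge, and those of the limit system shrink to a point.
\end{enumerate}

For $\kappa>0$ and $v\in L^2_\loc$ put
\[
G_\kappa(v):=v'+2\kappa v+v^2,\qquad\varphi_v(x):=\exp\Big(\kappa x+\int_0^xv\Big).
\]
The Gardner map $G_\kappa$ is continuous from $L^2$ to $H^{-1}$, and from $L^2_\loc$ to $H^{-1}_\loc$. The form of $L(G_\kappa(v))+\kappa^2$ is $\int|f'-(\kappa+v)f|^2\ge0$. Its null solutions are spanned by $\varphi_v$ and $s\varphi_v$, where $s:=\int_0^x\varphi_v^{-2}$. Since $\int s'/(1+s^2)\le\pi$, the Cauchy-Schwarz inequality shows that $(1+s^2)\varphi_v^2=(1+s^2)/s'$ is not integrable at either end. Thus $L(G_\kappa(v))$ is in the limit point case at $\pm\infty$. The mirror images of these statements hold for $-v'+2\kappa v+v^2$.

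\begin{lemma}\label{gardner}
Let $\kappa\ge\max(1,16R^2)$. Every $V$ with $\norm V_{H^{-1}}\le R$ equals $G_\kappa(v)$ for a unique $v$ with $\norm v\le2R$, and $V\mapsto v$ is Lipschitz. The function $\varphi_v$ is square integrable at $-\infty$. If $V$ is supported in $[0,\infty)$, so is $v$.
\end{lemma}

\begin{proof}
The equation reads $v=(\partial_x+2\kappa)^{-1}(V-v^2)$, where the inverse is convolution with $e^{-2\kappa x}1_{x>0}$. It has norm at most $1$ from $H^{-1}$ to $L^2$, and at most $(4\kappa)^{-1/2}$ from $L^1$ to $L^2$. So the right side is a contraction of the ball $\norm v\le2R$, with constant $1/2$, and it preserves support in $[0,\infty)$. Finally, $|\int_0^xv|\le\norm v|x|^{1/2}$.
\end{proof}

A pair $(q_-,q_+)$ is \emph{admissible} if $q_+\in H^{-1}$ is supported in $[0,\infty)$, $q_-\in H^{-1}_\loc$ is supported in $(-\infty,0]$, and $L(q_-)$ is bounded below. It is \emph{regular} if $q_-\in C_c^\infty(-\infty,0)$ and $q_+\in C_c^\infty(0,\infty)$. Admissible pairs \emph{converge} if $q_{+,j}\to q_+$ in $H^{-1}$, $q_{-,j}\to q_-$ in $H^{-1}_\loc$, and the $L(q_{-,j})$ have a common lower bound.

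\begin{lemma}\label{split}
\begin{enumerate}[(i)]
\item $\Q$ is the set of sums of admissible pairs. If pairs converge, their sums converge in $\Q$. If $q_j\to q$ in $\Q$, every splitting of $q$ is a limit of splittings of $q_j$.
\item Every admissible pair is a limit of regular pairs. If $L(q_-)\ge-\kappa_0^2$ and $\kappa>\kappa_0$, one can arrange that $L(q_{-,j})\ge-\kappa^2$. If $q_-\in H^{-1}$, one can instead arrange that $q_{-,j}\to q_-$ in $H^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\beta$ be smooth, with $\beta=0$ on $(-\infty,-3/2)$ and $\beta=1$ on $(-1,\infty)$. Put
\[
\Pi q:=(\partial_x+1)\big(1_{x>0}(\partial_x+1)^{-1}(\beta q)\big).
\]
Then $\Pi:H^{-1}(-2,\infty)\to H^{-1}$ is linear and bounded, and $\Pi q$ is supported in $[0,\infty)$ and equals $q$ on $(0,\infty)$. So $q=(q-\Pi q)+\Pi q$ is a splitting. For potentials bounded in $H^{-1}(-2,\infty)$, a common lower bound on $C_c^\infty(\R)$ is equivalent to a common lower bound on $C_c^\infty(-\infty,0)$. This follows from \eqref{form} and the localization formula for a quadratic partition of unity. As $q=q_-$ on $(-\infty,0)$, the first two claims follow. For the last one take $q_{+,j}:=q_++\Pi(q_j-q)$.

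(ii) Elements of $H^{-1}$ are approximated by translation, truncation and mollification. For general $q_-$, let $\phi$ be the solution of $L(q_-)\phi=-\kappa^2\phi$ which equals $e^{-\kappa x}$ for $x>0$. If $\phi(x_0)=0$, then $\phi1_{x>x_0}$ would violate the lower bound. Hence $\phi>0$. The function $v:=-\phi'/\phi-\kappa\in L^2_\loc$ vanishes for $x>0$, and $q_-=-v'+2\kappa v+v^2$. Now approximate $v$ in $L^2_\loc$ by elements of $C_c^\infty(-\infty,0)$.
\end{proof}

The two proofs also show that $L(q_+)$ and $L(q_-)$ are in the limit point case.

\begin{proposition}\label{refl}
Let $(q_{-,j},q_{+,j})$ be admissible pairs of Schwartz functions converging to $(q_-,q_+)$, and let $q_j$ be their sums. Assume that $L(q_{+,j})\geq-\kappa_0^2$ and $L(q_j)\ge-\kappa_0^2$, and let $h>\kappa_0$. Then the following holds:
\begin{enumerate}[(i)]
\item $\rho_+$ continues analytically to $\C_+\setminus i(0,\kappa_0]$. On $\Gamma$, the $\rho_{+,j}$ are uniformly bounded and converge pointwise to $\rho_+$.
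\item $\sigma$ continues analytically to $\Im k>\kappa_0$. On $\Lambda$, one has $\sigma_j\to\sigma$ pointwise and $|\sigma_j(k)|\le C|k|^C$.
\item The operators $P_j(t,x)$ are bounded uniformly in $j$ and locally uniformly in $(t,x)$. They converge strongly to $P(t,x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m_\pm(k^2):=\pm\psi'(0\mp)/\psi(0)$, where $\psi$ is the solution of $L(q_\pm)\psi=k^2\psi$ which is square integrable at $\pm\infty$. These Weyl functions map $\C_+$ to $\C_+$, and $m_{\pm,j}\to m_\pm$ by (W). In the first quadrant $\Im(ik+m_\pm)\ge\Re k$, so that
\begin{equation}\label{rho}
\rho_\pm=\frac{ik-m_\pm}{ik+m_\pm},\qquad|\rho_\pm|\le1+\frac{2|k|}{\Re k}.
\end{equation}
A direct computation gives
\[
\rho_+=-1-2ik\,m_0,\qquad 2ik\,\sigma=k^2M_{11}-2ikM_{12}-M_{22},
\]
where
\[
m_0:=\frac{-1}{ik+m_+},\qquad
M:=\frac1{m_++m_-}\begin{pmatrix}-1&\frac12(m_--m_+)\\ \frac12(m_--m_+)&m_+m_-\end{pmatrix}.
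\]
For the $j$th pair, $m_0$ is the Green function of $L(q_{+,j})$ at $(0,0)$, and $M$ is the Weyl matrix of $L(q_j)$. Both are Herglotz functions of $z=k^2$ whose measures are supported in $[-\kappa_0^2,\infty)$. By the Herglotz representation, such a function $f$ satisfies
\[
|f(z)|\le C|f(i)|(1+|z|^2)\Big(1+\frac1{\dist(z,[-\kappa_0^2,\infty))}\Big).
\]
The values at $z=i$ converge. By Vitali's theorem, $m_{0,j}$ and $M_j$ therefore converge locally uniformly off $[-\kappa_0^2,\infty)$. Together with \eqref{dist} this proves (ii). It also proves (i), if we use \eqref{rho} and the symmetry $\rho_+(-\bar k)=\overline{\rho_+(k)}$ for the bound on $|\Re k|\ge1$.

For (iii), let $\theta:=kx+4k^3t$ and $f\in L^2(-\infty,x)$. Then
\[
\int_{-\infty}^xe_kf=e^{-i\theta}\int_{-\infty}^xe^{ik(x-y)}f(y)\,dy .
\]
The last integral lies in the Hardy space $H^2(\C_+)$, so its vertical maximal function has $L^2$ norm at most $C\norm f$. On $\Gamma$ one has $|\Im\theta|\le h|x|+|t|(12h+4h^3)$. Hence $X:f\mapsto(\int e_kf)_{k\in\Gamma}$ is bounded from $L^2(-\infty,x)$ to $L^2(\Gamma)$. Since $P_j=\frac1{2\pi}X^{\mathsf T}\rho_{+,j}X$, where $X^{\mathsf T}$ is the transpose, the claim follows from (i) by dominated convergence.
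\end{proof}

\section{Schwartz potentials}\label{sec:schwartz}

Let $q$ be a Schwartz function and $u(t)=U^tq$. Denote by $f_\pm(t,x,k)\sim e^{\pm ikx}$, $x\to\pm\infty$, the Jost solutions of $L(u(t))$. At $t=0$ define the transmission and reflection coefficients by
\[
T(k)f_\mp(k)=f_\pm(-k)+r_\pm(k)f_\pm(k),\qquad k\in\R .
\]
Let $-\kappa_n^2$ be the eigenvalues of $L(q)$, and put $c_{\pm,n}:=\norm{f_\pm(0,\cdot,i\kappa_n)}^{-2}$. We collect the classical results that we need.

\begin{theorem}[\cite{Fa,Ma,DT,Dy,ZF,Ta}]\label{classical}
\begin{enumerate}[(i)]
\item The $r_\pm$ are Schwartz functions. The functions $e^{\mp ikx}f_\pm$ are analytic and $T$ is meromorphic in $\C_+$. They are continuous up to $\R$ and tend to $1$ as $k\to\infty$. The poles of $T$ are the finitely many points $i\kappa_n$. They are simple, with residues $i(\int f_+f_-)^{-1}$.
\item With $\ell:=-\log(1-|r_-|^2)$ and $\kappa>\max_n\kappa_n$,
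\[
\int q=\frac1\pi\int_\R\ell\,dk-4\sum_n\kappa_n,\qquad
\log T(i\kappa)=-\frac\kappa{2\pi}\int_\R\frac{\ell\,dk}{k^2+\kappa^2}+\sum_n\log\frac{\kappa+\kappa_n}{\kappa-\kappa_n}.
\]
\item $T$ and the $\kappa_n$ are conserved, and $e^{\pm4ik^3t}f_\pm$ solve $\psi_t=(2u+4k^2)\psi_x-u_x\psi$.
\item Let $\bF_+$ on $L^2(x,\infty)$ and $\bF_-$ on $L^2(-\infty,x)$ have the kernels $F_\pm(t,y+y')$, where
\[
F_\pm(t,s):=\frac1{2\pi}\int_\R r_\pm(k)e^{\pm i(ks+8k^3t)}\,dk+\sum_nc_{\pm,n}e^{\pm(8\kappa_n^3t-\kappa_ns)}.
\]
These operators are of trace class, and $u(t,x)=-2\partial_x^2\log\det(1+\bF_\pm)$. On the same spaces there are real invertible Volterra operators $1+B_\pm$ such that
\[
(1+B_\pm)e^{\pm ik\,\cdot}=f_\pm(t,\cdot,k)\quad(k\in\C_+),\qquad(1+B_\pm)(1+\bF_\pm)(1+B_\pm)^*=1 .
\]
\item Let $r$ be a Schwartz function with $r(-k)=\overline{r(k)}$ and $\sup|r|<1$. Let finitely many distinct $\kappa_n>0$ and numbers $c_n>0$ be given. Then there is a Schwartz potential with $r_-=r$, eigenvalues $-\kappa_n^2$, and $c_{-,n}=c_n$.
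\end{enumerate}
\end{theorem}

The last identity in (iv) is the operator form of the Marchenko equation. For a Schwartz potential $q_+$ supported in $[0,\infty)$ we write $u_+:=U^tq_+$ and
\begin{equation}\label{psiS}
\psi_-:=e^{-4ik^3t}f_-,\qquad\psi_+:=Te^{4ik^3t}f_+ ,
\end{equation}
where $f_\pm$ and $T$ are those of $u_+$. The Green function of $L(u_+)$ is then
\begin{equation}\label{green}
g(y,y';k^2)=\frac{\psi_+(y)\psi_-(y')}{-2ik},\qquad y\ge y'.
\end{equation}
We will see in Section \ref{sec:right} that \eqref{psiS} agrees with \eqref{psi}.

\begin{proposition}\label{step1}
Let $q_+$ be a Schwartz potential supported in $[0,\infty)$, with $L(q_+)\ge-\kappa_0^2$, and let $h>\kappa_0$. Then $P=P(t,x)$ equals $\bF_-$. In particular $1+P>0$, and for $k,l\in\C_+$
\begin{equation}\label{gram}
\int_{-\infty}^xe_k\,(1+P)^{-1}e_l\,dy=\int_{-\infty}^x\psi_-(t,y,k)\psi_-(t,y,l)\,dy .
\end{equation}
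Moreover, for $\Im k>\kappa_0$,
\begin{equation}\label{bounds}
\norm{\psi_-}_{L^2(-\infty,x)}\ge\frac{\norm{e_k}_{L^2(-\infty,x)}}{\norm{1+P}^{1/2}},\qquad
\norm{\psi_+}_{L^2(x,\infty)}\le\frac{2\norm{1+P}^{1/2}}{(\Im k-\kappa_0)\norm{e_k}_{L^2(-\infty,x)}}.
\end{equation}
\end{proposition}

\begin{proof}
At $t=0$ one has $f_-=e^{-ikx}$ for $x\le0$. Hence $r_-=Tf_+(0,0,k)-1=\rho_+$. This function is meromorphic in $\C_+$, with residue $ic_{-,n}$ at $i\kappa_n$. Test \eqref{P} against two functions in $C_c^\infty(-\infty,x)$ and move $\Gamma$ down to $\R$. This is allowed because $e^{-2i\theta}$ is bounded between the two curves. The residue theorem gives $P=\bF_-$.

Thus $(1+P)^{-1}=(1+B_-)^*(1+B_-)$. As $(1+B_-)e_k=\psi_-$, we obtain \eqref{gram}. The choice $l=-\bar k$ gives the first bound in \eqref{bounds}. By \eqref{green}, the operator $1_{(x,\infty)}(L(u_+)-k^2)^{-1}1_{(-\infty,x)}$ has norm
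\[
\frac1{2|k|}\,\norm{\psi_+}_{L^2(x,\infty)}\norm{\psi_-}_{L^2(-\infty,x)}.
\]
The second bound now follows from \eqref{dist}.
\end{proof}

\begin{proposition}\label{step2}
Let $(q_-,q_+)$ be a regular pair with sum $q$. Assume that $L(q)\geq-\kappa_0^2$ and $L(q_+)\ge-\kappa_0^2$, and let $h>\kappa_0$, $t>0$. Define $K$ by \eqref{K} and \eqref{psiS}. Then $K$ is of trace class, $1+K>0$, and \eqref{formula} holds. Moreover, for $\Im k>\kappa_0$,
\begin{equation}\label{gram2}
\big\langle(1+K(t,x))^{-1}\psi_+,\psi_+\big\rangle_{L^2(x,\infty)}=\int_x^\infty|\Xi|^2 ,
\end{equation}
where $\Xi$ solves $L(U^tq)\Xi=k^2\Xi$ and does not depend on the endpoint $x$.
\end{proposition}

\begin{proof}
We mark the objects attached to $q$ with a superscript $q$; the unmarked ones belong to $q_+$. Let $t=0$ and $k\in\R\setminus\{0\}$. Near $x=0$ the function $f_-^q$ is a multiple of
\[
e^{-ikx}+\rho_-e^{ikx}=(1-\rho_+\rho_-)(\psi_-+\sigma\psi_+).
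\]
So it is a multiple of $\psi_-+\sigma\psi_+$ on $x\ge0$. For large $x$ one has $T(\psi_-+\sigma\psi_+)=e^{-ikx}+(r_++T^2\sigma)e^{ikx}$. Therefore
\begin{equation}\label{rsplit}
r_+^q=r_++T^2\sigma .
\end{equation}

If $b$ lies to the right of the support of $q_+$, then $r_+=e^{-ikb}(Tf_-(0,b,k)-e^{-ikb})$. Thus $r_+$ is meromorphic in $\C_+$, has residue $ic_{+,n}$ at $i\kappa_n$, and tends to zero at infinity in the strip $0\le\Im k\le h$. The same holds for $r_+^q$. For $t>0$ we may therefore move the contour in $F_+$ and $F_+^q$ up to $\Lambda$, which absorbs the sums over the eigenvalues. By \eqref{rsplit},
\[
\bF_+^q-\bF_+=\frac1{2\pi}\int_\Lambda T^2\sigma\,e^{8ik^3t}\,e^{ik\,\cdot}\otimes e^{ik\,\cdot}\,dk .
\]
The integral converges in trace norm, since $|e^{8ik^3t}|=e^{8h^3t-24ht(\Re k)^2}$ on $\Lambda$. Conjugating by $1+B_+$ we find
\[
1+K=(1+B_+)(1+\bF_+^q)(1+B_+)^*>0 .
\]
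Since $(1+B_+)^*(1+B_+)=(1+\bF_+)^{-1}$, it follows that
\[
\det(1+\bF_+^q)=\det(1+\bF_+)\det(1+K).
\]
Theorem \ref{classical}(iv) gives \eqref{formula}. Finally, $(1+K)^{-1}=S^*S$ with $S:=(1+B_+^q)(1+B_+)^{-1}$, and $S\psi_+=Te^{4ik^3t}f_+^q=:\Xi$.
\end{proof}

\section{Inverse scattering on the right half line}\label{sec:right}

The aim of this section is to prove Theorem \ref{main}(i). We fix $q_+\in H^{-1}$ supported in $[0,\infty)$ and write $u_+:=U^tq_+$. The first step is to show that the functions \eqref{psiS}, including their normalization, depend continuously on the potential.

\begin{proposition}\label{cont}
Let $p_j$ be Schwartz potentials supported in $[0,\infty)$, with $p_j\to q_+$ in $H^{-1}$ and $L(p_j)\ge-\kappa_0^2$. Let $0\le t_j\to t$. For every $x$, the functions $\psi_{-,j}(t_j,\cdot,k)$ converge in $H^1(-\infty,x)$ and the functions $\psi_{+,j}(t_j,\cdot,k)$ converge in $H^1(x,\infty)$, locally uniformly in $\Im k>\kappa_0$.

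The limits $\psi_\pm$ do not depend on the sequences. They solve $L(u_+(t))\psi=k^2\psi$, have no zeros, and are related by the second formula in \eqref{psi}. Moreover, the solutions $U^tp_j$ are bounded in $L^2_\loc([0,\infty)\times\R)$.
\end{proposition}

\begin{proof}
Let $t_*\ge\sup_jt_j$ and $u_j(t):=U^tp_j$. By \cite{KV}, $u_j\to u_+$ in $C([0,t_*];H^{-1})$.

{\em Case $k=i\kappa$ with $\kappa$ large.} Put
\[
\chi_j:=e^{-\kappa x+4\kappa^3t}\psi_{-,j}(t,x,i\kappa),\qquad v_j:=\partial_x\log\chi_j .
\]
By Lemma \ref{gardner}, $u_j=G_\kappa(v_j)$, and $v_j$ converges in $C([0,t_*];L^2)$. Inserting $u_j=G_\kappa(v_j)$ in Theorem \ref{classical}(iii) and dropping the index, we get
\begin{equation}\label{flux}
\partial_t\log\chi=-v_{xx}+6\kappa v^2+2v^3,\qquad v_t=\partial_x(-v_{xx}+6\kappa v^2+2v^3).
\end{equation}
Integration by parts gives, for a smooth bounded weight $\omega(x)$ with bounded derivatives,
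\begin{equation}\label{kato}
\frac d{dt}\int\omega v^2+\int\omega'\big(3v_x^2+8\kappa v^3+3v^4\big)=\int\omega'''v^2 .
\end{equation}
Take $\omega=\tanh$ and use $8\kappa|v|^3\le v^4+16\kappa^2v^2$. Then $\int_0^{t_*}\!\int\omega'((\partial_xv_j)^2+v_j^4)$ is bounded. This gives the bound on $u_j$ in $L^2_\loc$. By interpolation it also shows that $v_j$ converges in $L^3(\omega'dx\,dt)$.

At $t=0$ one has $\log\chi_j=\int_0^xv_j$, since $\chi_j=1$ for $x\le0$. Integrating the first equation in \eqref{flux} against $\omega'$, we see that $\int\omega'\log\chi_j(t_j)\,dx$ converges. As $\partial_x\log\chi_j(t_j)$ converges in $L^2$, it follows that $\log\chi_j(t_j,x)$ converges for every $x$.

{\em General $k$.} Fix $x$ and let $c_j(k):=\psi_{-,j}(t_j,x,k)$. Let $g_j$ be the Green function of $L(u_j(t_j))$. By \eqref{green},
\begin{equation}\label{cj}
\psi_{-,j}=c_j\,\frac{g_j(\cdot,x)}{g_j(x,x)}\ \text{ on }(-\infty,x),\qquad
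\psi_{+,j}=\frac{-2ik}{c_j}\,g_j(\cdot,x)\ \text{ on }(x,\infty).
\end{equation}
By Proposition \ref{refl}(iii), applied to the pairs $(0,p_j)$, the operators $P_j(t_j,x)$ are uniformly bounded. The first bound in \eqref{bounds} and (R) then show that the analytic functions $1/c_j$ are locally uniformly bounded in $\Im k>\kappa_0$. They have no zeros, and by the first case they converge to nonzero limits on a ray of the imaginary axis. By the theorems of Vitali and Hurwitz they converge locally uniformly to a function without zeros. Now \eqref{cj} and (R) give the convergence of $\psi_{\pm,j}$. Interlacing two sequences shows that the limits do not depend on them.

The differential equation passes to the limit, and so do the identities
\[
\psi_+\psi_-=-2ik\,g(x,x)\ne0,\qquad(\psi_+/\psi_-)'=2ik/\psi_-^2 .
\]
As $x\to\infty$, one has $\psi_+\to0$, and $g(x,x)\to i/(2k)$ by the resolvent identity. Hence $\psi_+/\psi_-\to0$, and $\psi_-^{-2}$ is integrable at $+\infty$. This gives the second formula in \eqref{psi}.
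\end{proof}

We now construct a special approximation. By Lemma \ref{gardner}, $q_+=G_\kappa(v)$ for some $\kappa$ and some $v\in L^2$ supported in $[0,\infty)$. Choose $v_n\in C_c^\infty(0,\infty)$ with $v_n\to v$ in $L^2$, and put $p_n:=G_\kappa(v_n)$. Then $L(p_n)\ge-\kappa^2$. Moreover $-\kappa^2$ is not an eigenvalue, because $f_-(0,\cdot,i\kappa)=\varphi_{v_n}$ grows at $+\infty$. Fix $h>\kappa$.

For $\delta>0$, Theorem \ref{classical}(v) provides a Schwartz potential $p_{n,\delta}$ with the same eigenvalues as $p_n$, whose $r_-$ and norming constants $c_{-,\cdot}$ are those of $p_n$ divided by $1+\delta$. Its operator $\bF_-$ is thus $P_n/(1+\delta)$ at all times. At $t=0$ and for $x\le0$, the operator $\bF_-$ of $p_n$ vanishes, since $B_-$ does. By Theorem \ref{classical}(iv), $p_{n,\delta}$ is therefore supported in $[0,\infty)$. By analytic continuation, its coefficient $\rho_+$ is $\rho_{+,n}/(1+\delta)$.

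\begin{lemma}\label{damp}
If $n_j\to\infty$ and $\delta_j\to0$, then $p_{n_j,\delta_j}\to q_+$ in $H^{-1}$.
\end{lemma}

\begin{proof}
Let $p$ be a Schwartz potential whose spectrum lies above $-\kappa^2$, and let $\nu:=\partial_x\log f_-(0,x,i\kappa)-\kappa$. Then $p=G_\kappa(\nu)$ and $\int\nu=-\log T(i\kappa)$. Hence $\norm\nu^2=\int p+2\kappa\log T(i\kappa)$, and Theorem \ref{classical}(ii) gives
\[
\norm\nu^2=\frac1\pi\int_\R\frac{k^2}{k^2+\kappa^2}\log\frac1{1-|r_-|^2}\,dk+\sum_m\Big(2\kappa\log\frac{\kappa+\kappa_m}{\kappa-\kappa_m}-4\kappa_m\Big).
\]
Damping decreases the integral and does not change the sum. So the functions $\nu_j$ attached to $p_{n_j,\delta_j}$ satisfy
\begin{equation}\label{normle}
\norm{\nu_j}\le\norm{v_{n_j}}\to\norm v .
\end{equation}
They are supported in $[0,\infty)$. Let $\nu$ now be the weak limit of a subsequence. We claim that $\nu=v$.

Let $\phi:=\varphi_\nu$. In terms of $F=\psi/\phi$, the equation $L(G_\kappa(\nu))\psi=z\psi$ reads
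\begin{equation}\label{string}
F'=\phi^{-2}J,\qquad J'=-(z+\kappa^2)\phi^2F .
\end{equation}
For the solution which is square integrable at $+\infty$ one has $J(0)/F(0)=m_+-\kappa$. Along the subsequence $\varphi_{\nu_j}\to\phi$ locally uniformly. By (W), the Weyl function $m_+$ of $G_\kappa(\nu)$ is the limit of those of $p_{n_j,\delta_j}$. Since $\rho_{+,n_j}/(1+\delta_j)\to\rho_+$, formula \eqref{rho} shows that this limit is the Weyl function of $q_+$.

On $x\ge0$, \eqref{string} is the equation of a string with length coordinate $s=\int_0^x\phi^{-2}$ and mass function $\mu=\int_0^x\phi^2$. It is in the limit point case. By Krein's uniqueness theorem \cite{KK,DM}, such a string is determined by its Weyl function $-F(0)/J(0)$. The string in turn determines $\phi$, because $d\mu/ds=\phi^4$ and $dx=\phi^2ds$. Hence $\varphi_\nu=\varphi_v$, which proves the claim.

Thus $\nu_j\rightharpoonup v$, and by \eqref{normle} the convergence is strong. It remains to apply $G_\kappa$.
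\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Fix $t$, $x$ and $k\in\Lambda$, and let $\psi_\pm$ be the limits in Proposition \ref{cont}. By Propositions \ref{refl} and \ref{step1}, $P_n\to P$ strongly and $1+P_n>0$. Hence $P$ is self-adjoint, $1+P\ge0$, and $(1+\delta+P_n)^{-1}\to(1+\delta+P)^{-1}$ strongly for each $\delta>0$. Applying \eqref{gram} to $p_{n,\delta}$, we obtain
\[
(1+\delta)\int_{-\infty}^xe_k\,(1+\delta+P)^{-1}e_{ih}\,dy=\lim_{n\to\infty}\int_{-\infty}^x\psi_{-,n,\delta}(t,y,k)\,\psi_{-,n,\delta}(t,y,ih)\,dy .
\]
Given any $\delta_j\downarrow0$, choose $n_j\ge j$ such that for $\delta=\delta_j$ the term of index $n_j$ on the right is within $1/j$ of its limit. By Lemma \ref{damp} and Proposition \ref{cont}, the limit \eqref{Z} exists, and
\[
Z(t,x,k)=\int_{-\infty}^x\psi_-(t,y,k)\,\psi_-(t,y,ih)\,dy .
\]
The function $\psi_-(t,\cdot,ih)$ is a limit of positive functions and has no zeros. So it equals $\varphi$, and it solves $L(u_+)\varphi=-h^2\varphi$. This proves (i). It also shows that the functions \eqref{psi} are the limits in Proposition \ref{cont}.
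\end{proof}

\section{Adding the left half line}\label{sec:left}

The main result of this section is the following.

\begin{proposition}\label{limit}
Let regular pairs $(q_{-,j},q_{+,j})$, with sums $q_j$, converge to an admissible pair with sum $q$. Let $0\le t_j\to t$, and let $h$ be large enough.
\begin{enumerate}[(i)]
\item If $t>0$, then $K(t,x)$ is of trace class and $1+K(t,x)>0$ for all $x$. Moreover, for every $a$,
\[
U^{t_j}q_j-U^{t_j}q_{+,j}\to-2\partial_x^2\log\det(1+K(t,x))\qquad\text{in }L^2(a,\infty).
\]
\item If $t=0$, then $U^{t_j}q_j\to q$ in $H^{-1}(a,\infty)$ for every $a$.
\end{enumerate}
\end{proposition}

Choose $\kappa_0$ as in Proposition \ref{refl}, and take $h$ larger than $\kappa_0$ and than the number $\kappa$ of Lemma \ref{damp}. We first consider $t>0$, and may then assume that $t_j\ge t/2$. On $\Lambda$,
\[
\norm{e_k}_{L^2(-\infty,x)}^{-1}=\sqrt{2h}\,e^{-hx+4h^3t-12ht(\Re k)^2}.
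\]
So by \eqref{bounds} and Proposition \ref{refl}(iii), the norm of $\psi_{+,j}(t_j,\cdot,k)$ in $L^2(a-1,\infty)$ has Gaussian decay on $\Lambda$, uniformly in $j$. Test its equation against $\beta^2\bar\psi_{+,j}$, where $\beta$ is a cutoff to $(a-1,\infty)$, and use \eqref{form}. This gives
\begin{equation}\label{gauss}
\norm{\psi_{+,j}(t_j,\cdot,k)}_{H^1(a,\infty)}\le C|k|e^{-c(\Re k)^2},\qquad k\in\Lambda,
\end{equation}
with $C,c>0$ independent of $j$. The limit $\psi_+$ obeys the same bound. The next lemma uses this decay as a substitute for analyticity in $x$.

\begin{lemma}\label{ucp}
Let $t>0$, and let $\gamma$ be measurable on $\Lambda$ with $|\gamma(k)|\le C|k|^C$. If $f:=\int_\Lambda\gamma(k)\psi_+(t,\cdot,k)\,dk$ vanishes on an open interval, then $f=0$.
\end{lemma}

\begin{proof}
Put $f_n:=\int_\Lambda(k^2+h^2)^n\gamma\,\psi_+\,dk$. By \eqref{gauss}, $f_n\in H^1_\loc$ and $(L(u_+)+h^2)f_n=f_{n+1}$. On each bounded interval $I$ one has $\norm{f_n}_{L^2(I)}\le C^{n+1}n!$. All the $f_n$ vanish near some point $x_0$, so by variation of constants
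\[
f_n(y)=-\int_{x_0}^y\varphi(y)\varphi(y')\Big(\int_{y'}^y\varphi^{-2}\Big)f_{n+1}(y')\,dy' .
\]
On a bounded interval $I\ni x_0$ the kernel is $O(|y-y'|)$. The $n$th power of this Volterra operator thus has norm at most $C^n/(2n-1)!$. Hence $\norm f_{L^2(I)}\le C^{n+1}n!/(2n-1)!\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
(i) By \eqref{gauss}, Propositions \ref{refl}(ii) and \ref{cont}, and dominated convergence, $K_j(t_j,x)\to K(t,x)$ in trace norm for every $x$. By Proposition \ref{step2}, $1+K(t,x)\ge0$.

Suppose that $f\in L^2(x,\infty)$ is annihilated by $1+K(t,x)$, and extend it by zero. For $a<x$, the form of the nonnegative operator $1+K(t,a)$ vanishes at $f$, so this operator annihilates $f$ as well. Hence on all of $\R$
\[
f=\int_\Lambda\gamma\,\psi_+\,dk,\qquad\gamma(k):=-\frac{\sigma(k)}{2\pi}\int\psi_+(t,y,k)f(y)\,dy .
\]
As $f$ vanishes on $(-\infty,x)$, Lemma \ref{ucp} gives $f=0$. Thus $1+K(t,x)>0$.

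Let $\HH:=L^2(\Lambda)$, and let $\mathfrak S_1$ be the trace class on $\HH$. Put $\Psi(y):=\psi_+(t,y,\cdot)$ and $\Phi(y):=\frac1{2\pi}\sigma\Psi(y)$. The identity $\det(1+XY)=\det(1+YX)$ for Hilbert-Schmidt operators gives
\begin{equation}\label{A}
\det(1+K(t,x))=\det(1+A(x)),\qquad A(x):=\int_x^\infty\Phi(y)\otimes\Psi(y)\,dy .
\end{equation}
By dominated convergence, $\Psi_j\to\Psi$ and $\Phi_j\to\Phi$ in $H^1((a,\infty);\HH)$. Hence $A_j\to A$ uniformly on $[a,\infty)$ in $\mathfrak S_1$, and $A_j'\to A'$ in $H^1((a,\infty);\mathfrak S_1)$. The operator $1+A(x)$ is invertible, continuous in $x$, and tends to $1$ as $x\to\infty$. So its inverse is bounded on $[a,\infty)$. We can therefore pass to the limit in $L^2(a,\infty)$ in
\begin{equation}\label{logdet}
\partial_x^2\log\det(1+A_j)=\tr\big[(1+A_j)^{-1}A_j''\big]-\tr\big[((1+A_j)^{-1}A_j')^2\big].
\end{equation}
Together with Proposition \ref{step2} this proves (i).

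(ii) Fix $a$ and take $\kappa>\kappa_0$ large. Let $f_{+,j}$ be the Jost solution of $U^tq_j$, and put $v_j:=-\partial_x\log f_{+,j}(t,x,i\kappa)-\kappa$. Then
\[
U^tq_j=-\partial_xv_j+2\kappa v_j+v_j^2 .
\]
By the symmetry $(t,x)\mapsto(-t,-x)$, $v_j$ satisfies the second equation in \eqref{flux}, and hence \eqref{kato}. On $(a-2,\infty)$, the function $v_j(0)$ depends only on the restriction of $q_j$ to that interval. Apply the mirror image of Lemma \ref{gardner} to $\beta q_j$, where the cutoff $\beta$ equals $1$ there and vanishes near $-\infty$. It shows that $v_j(0)$ converges in $L^2(a-2,\infty)$ to some $v$, with $q=-v'+2\kappa v+v^2$ on this interval.

Let $\omega$ vanish for $x\le a-1$ and have derivative $\omega'=b^4$, with $b\in C_c^\infty(\R)$. Then $|\omega'''|\le Cb^2$, so that $\omega'''v_j^2\le\omega'v_j^4+C$ on the support of $b$. Also $8\kappa|v_j|^3\le v_j^4+C$. Thus \eqref{kato} yields
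\begin{equation}\label{KO}
\int\omega\,v_j(t_j)^2+\int_0^{t_j}\!\!\int\omega'v_j^4\le\int\omega\,v_j(0)^2+Ct_j .
\end{equation}
Varying $b$, we see that $\int_0^{t_j}\!\int_Iv_j^4$ is bounded for every compact $I\subset(a-1,\infty)$. By \eqref{flux} and H\"older's inequality, $v_j(t_j)-v_j(0)\to0$ in the sense of distributions on $(a-1,\infty)$.

Now choose $\omega$ positive on $(a-1,\infty)$ and equal to $1$ on $[a,\infty)$. Then $\omega^{1/2}v_j(t_j)\rightharpoonup\omega^{1/2}v$ in $L^2$, and by \eqref{KO} the convergence is strong. Hence $v_j(t_j)\to v$ in $L^2(a,\infty)$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By Lemma \ref{split}(ii) there are regular pairs with $q_{\pm,j}\to q_\pm$ in $H^{-1}$. Then $U^tq_j\to U^tq$ and $U^tq_{+,j}\to U^tq_+$ in $H^{-1}$, and Proposition \ref{limit}(i) gives the claim.
\end{proof}

\section{Proof of Theorem \ref{semiflow} and Corollary \ref{cor}}\label{sec:appl}

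\begin{proof}[Proof of Theorem \ref{semiflow}]
Let $(q_-,q_+)$ be admissible and $t\ge0$. By Proposition \ref{limit}, the solutions issued from any approximating sequence of regular pairs converge in every $H^{-1}(a,\infty)$. Since two sequences can be interlaced, the limit $U^t(q_-,q_+)$ does not depend on the sequence. For $t>0$ it equals the right side of \eqref{formula}. It lies in $\Q$, because the flow of Schwartz potentials preserves the lower bound of $L$.

Suppose that admissible pairs converge and that $t_j\to t$. Approximate the $j$th pair by a regular one so closely that the two pairs, and the two solutions at time $t_j$, are at distance less than $1/j$ in $H^{-1}(-j,\infty)$. By Lemma \ref{split}(ii) this can be done with a common lower bound. Proposition \ref{limit} applies to the new sequence. It shows that $U^t(q_-,q_+)$ is sequentially continuous in $t$ and in the pair.

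If $q=q_-+q_+\in H^{-1}$, then $U^t(q_-,q_+)=U^tq$ by Theorem \ref{main}. A general $q\in\Q$ is a limit of potentials $q_j\in H^{-1}$, and by Lemma \ref{split}(i) every splitting of $q$ is a limit of splittings of the $q_j$. Thus $U^t(q_-,q_+)=\lim U^tq_j$ depends only on $q$. The same lemma gives sequential continuity on $[0,\infty)\times\Q$. Uniqueness and the semigroup law follow by density.

It remains to verify the equation. For approximating regular pairs put $u_{+,j}:=U^tq_{+,j}$ and $d_j:=U^tq_j-u_{+,j}$. Then
\[
\partial_td_j=-\partial_x^3d_j+3\partial_x(2u_{+,j}d_j+d_j^2).
\]
In $L^2_\loc((0,\infty)\times\R)$, the sequence $d_j$ converges strongly by Proposition \ref{limit}(i), and $u_{+,j}$ converges weakly by Proposition \ref{cont}. So the equation passes to the limit. Finally, $u_+$ solves KdV in the sense of distributions, by \cite[Theorem 1.2]{KV} and scaling. Adding the two equations completes the proof.
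\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The extended flow commutes with translations, by density. So we may assume that $q=\tilde q$ on $(0,\infty)$, and choose splittings with the same $q_+$. Then $u_+$ and $\psi_+$ are the same for $q$ and $\tilde q$.

(i) Put $d:=U^tq-u_+$ and $\tilde d:=U^t\tilde q-u_+$. We claim that if $u_+\in H^n_\loc(I)$ for an integer $n\ge-1$, then $d,\tilde d\in H^{n+1}_\loc(I)$. Indeed, differentiating $\psi_+''=(u_+-k^2)\psi_+$ and using \eqref{gauss}, we get $\Psi,\Phi\in H^{n+2}_\loc(I;\HH)$. Since $n+2\ge1$, the product rule gives $A\in H^{n+3}_\loc(I;\mathfrak S_1)$, and the claim follows from \eqref{logdet}.

As $u_+=U^t\tilde q-\tilde d$, induction from $n=-1$ shows that $u_+\in H^N_\loc(I)$. Hence $d-\tilde d\in H^{N+1}_\loc(I)$. For the last statement take $\tilde q=\beta q\in H^N(\R)$ with a cutoff $\beta$, and use that the flow preserves $H^N(\R)$ \cite{BS,KPV1,Bo,KV}.

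(ii) Let $U^tq=U^t\tilde q$ on $(b,\infty)$. For $\Im k$ large let $n(x,k)$ and $\tilde n(x,k)$ denote the left side of \eqref{gram2} for $q$ and $\tilde q$. Approximate $q$ in $H^{-1}$ by regular pairs and pass to the limit in \eqref{gram2}, using (R). For $x\ge b$ we obtain
\[
\frac{n(x,k)}{n(b,k)}=\frac{\int_x^\infty|g(y,b;k^2)|^2\,dy}{\int_b^\infty|g(y,b;k^2)|^2\,dy},
\]
where $g$ is the Green function of $L(U^tq)$. The right side depends only on the restriction of $U^tq$ to $(b,\infty)$. Hence $n/\tilde n$ is constant for $x\ge b$. The constant is $1$, because $\norm{K(t,x)}$ and $\norm{\tilde K(t,x)}$ tend to $0$ as $x\to\infty$.

On $L^2(b,\infty)$ consider the function
\[
\big\langle\big[(1+K)^{-1}-(1+\tilde K)^{-1}\big]\psi_+(k),\psi_+(l)\big\rangle .
\]
It is analytic in $k$, antianalytic in $l$, and zero for $k=l$. So it vanishes identically. The self-adjoint operators $K$ and $\tilde K$ have their ranges in the closed span of the $\psi_+(k)$. Therefore $K(t,b)=\tilde K(t,b)$, that is,
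\[
\int_\Lambda(\sigma-\tilde\sigma)(k)\,\psi_+(t,y,k)\,\psi_+(t,y',k)\,dk=0\qquad\text{for }y,y'>b .
\]
By Lemma \ref{ucp}, applied first in $y$ and then in $y'$, this holds for all $y,y'\in\R$. Thus $U^tq=U^t\tilde q$ by \eqref{formula}. Since the flow on $H^{-1}$ is reversible, $q=\tilde q$.
\end{proof}

\end{document}
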